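\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\newcommand{\cx}{\mathbb{C}}
\newcommand{\hthree}{\mathbb{H}^3}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\Vren}{V_{\rm ren}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Drilling links, renormalized volume and Schwarzian derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}
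\maketitle

\begin{abstract}
\noindent
Drilling a link of length $L$ out of a geometrically finite hyperbolic 3-manifold changes the projective boundary by a quadratic differential of $L^1$-norm at most $920L$. The link need not be short or geodesic. For geodesic links with large tubes the constant tends to $\pi$, which is optimal. We also prove a uniform $L^1$-bound for cone deformations starting at any cone angle.
\end{abstract}

The boundary at infinity of a hyperbolic 3-manifold carries a conformal structure and a finer projective structure. When a link is drilled out of a geometrically finite manifold $M$, one usually gives the complement the hyperbolic metric $\hat M$ with the same conformal boundary. The projective boundary then moves by a holomorphic quadratic differential $\Phi$, a Schwarzian derivative. This paper is about the size of $\Phi$.

Such estimates go back to McMullen's proof that cusps are dense \cite{Mc1} and its generalization by Canary, Culler, Hersonsky and Shalen \cite{CCHS}. There the curves are short on the conformal boundary. Bromberg \cite{Br} treated any collection of short geodesics, of total length $L$, by decreasing the cone angle with the methods of Hodgson and Kerckhoff \cite{HK}. He proved $\|\Phi\|_\infty\le CL$, where $C$ depends on the injectivity radius of the conformal boundary and on the distance from the projective boundary to the Fuchsian structure. His theorem also applies to cone-manifolds. Bridgeman and Bromberg \cite{BB} later obtained a bound with a universal constant, $\|\Phi\|_2\le C\sqrt L$, for short geodesics in convex cocompact manifolds with incompressible boundary. This is the strongest uniform estimate we know of.

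We prove that $\|\Phi\|_1\le 920L$ for every link that can be drilled. There is no hypothesis on its length, on its tube radius or on the boundary of $M$. The $L^2$-bound follows, now for links of any length, and so does an $L^\infty$-bound with the optimal dependence on the injectivity radius.

A cone deformation is not known to exist in this generality, so we vary the conformal boundary instead. The difference $V$ of the renormalized volumes of $\hat M$ and $M$ is a pluriharmonic function on Teichm\"uller space with differential $\Re\Phi$. By Harnack's inequality, a one-sided bound on $V$ bounds $\|\Phi\|_1$. We get such bounds from the smearing construction that Gromov and Thurston used to show that Dehn filling decreases volume \cite[Chapter 6]{Th}. The difficulty is that $V$ itself is not known to be $O(L)$. For closed manifolds the best general bound on the change in volume, due to Viaggi \cite{Vi}, is $CL/R$ for tube radius $R<1$. We show that all but $O(L)$ of $V$ is carried by pieces of $\hat M$ whose boundaries have total area $O(L)$, and that this part survives a bounded change of the conformal boundary.

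The paper is organized as follows.

In \S1 we fix notation and state the theorems.

In \S2 we recall the facts we need about ends and renormalized volume.

In \S3 we write $V$ as the integral of a non-negative function on $\hat M$.

\S4 contains the main argument, the bound for arbitrary links.

In \S5 we bound $V$ for geodesic links and obtain the constant $\pi$.

In \S6 we treat cone-manifolds, by a separate infinitesimal argument.

In \S7 we derive the pointwise and $L^p$-bounds and show that they are sharp.

\section{Drilling geometrically finite manifolds}

Unless stated otherwise, a hyperbolic manifold $M=\hthree/\Gamma$ is oriented, non-elementary and geometrically finite, with infinite volume and no rank one cusps. Rank two cusps are allowed. The conformal boundary $X=\Omega/\Gamma$ is a closed Riemann surface, possibly disconnected or compressible. We write $\sigma$ for its hyperbolic metric and $\Sigma$ for its projective structure.

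The difference of two projective structures on $X$ is the Schwarzian derivative of the charts of one in the charts of the other. It is a holomorphic quadratic differential $\Phi=\phi\,dz^2$. We put $\|\Phi(z)\|=|\phi(z)|/\sigma(z)^2$ and take $L^p$-norms with respect to hyperbolic area. In particular $\|\Phi\|_1=\int_X|\phi|\,dx\,dy$.

A smooth link $\cC\subset M$ is {\em drillable} if $M\setminus\cC$ has a hyperbolic structure $\hat M$, with a rank two cusp at each component of $\cC$, such that the inclusion extends to an isomorphism of conformal boundaries. Every geodesic link is drillable, by \cite[Theorem 1.2.1]{Ko}, Thurston's hyperbolization theorem and the Ahlfors--Bers theory. Let $\hat\Sigma$ be the projective boundary of $\hat M$. Let $L_c$ be the length in $M$ of a component $c$, and let $L_\cC=\sum L_c$.

\begin{theorem}\label{main}
If $\cC$ is any drillable link in $M$, then
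$$\|\hat\Sigma-\Sigma\|_1\le 920\,L_\cC.$$
\end{theorem}

The next result identifies the best constant when the tubes are large. The renormalized volume $\Vren$ is defined in \S2.

\begin{theorem}\label{sharp}
For any drillable link,
$$\|\hat\Sigma-\Sigma\|_1\le 2\big(\Vren(\hat M)-\Vren(M)\big).$$
If the components $c$ are geodesics with disjoint embedded tubes of radii $R_c$, then
$$\|\hat\Sigma-\Sigma\|_1\le \pi\sum_c L_c\left(1+e^{-2R_c}\coth 2R_c\right).$$
The factor $\pi$ cannot be decreased, even for a single arbitrarily short geodesic.
\end{theorem}

For short geodesics one can take $e^{-2R_c}=O(L_c)$ by \cite{Me}, so the bound is $\pi\sum L_c(1+O(L_c))$.

Now let $M_\alpha$ be a geometrically finite cone-manifold with singular locus $\cC$ and all cone angles $\alpha$. Assume that the tube radius is at least $\sinh^{-1}\sqrt2$ and that each component of $\cC$ has length at most the constant $\ell_0(\alpha)$ of \cite[Theorem 1.2]{Br}. That theorem gives cone-manifolds $M_t$, $0\le t\le\alpha$, with cone angle $t$ and fixed conformal boundary. Let $\Sigma_t$ be the projective boundary of $M_t$ and $L_\cC(t)$ the length of its singular locus.

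\begin{theorem}\label{cone}
There is a universal constant $C$ such that, for all $t\le\alpha$,
$$\|\Sigma_\alpha-\Sigma_t\|_1\le C(\alpha-t)L_\cC(\alpha).$$
\end{theorem}

\begin{cor}\label{norms}
There is a universal constant $C$ such that, in the settings of Theorems \ref{main} and \ref{cone} respectively,
$$\|(\hat\Sigma-\Sigma)(z)\|\le \frac{C\,L_\cC}{\min\{1,\inj(z)\}}
\quad\text{and}\quad
\|(\Sigma_\alpha-\Sigma_t)(z)\|\le \frac{C(\alpha-t)L_\cC(\alpha)}{\min\{1,\inj(z)\}},$$
where $\inj(z)$ is the injectivity radius of $\sigma$ at $z$. If $X$ is incompressible in $M$, then for every drillable link and $1\le p<\infty$,
$$\|\hat\Sigma-\Sigma\|_p\le 3^{1-1/p}(920L_\cC)^{1/p}.$$
\end{cor}

The second inequality contains \cite[Theorem 1.3]{Br} and removes the dependence of its constant on $\Sigma_\alpha$. The case $p=2$ of the third is the drilling estimate of \cite{BB} without the shortness hypothesis.

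\medskip\noindent
{\bf Remark.} The best constant in Theorem \ref{main} lies between $\pi$ and $920$. We expect it to be $\pi$, but we have not proved this. Theorem \ref{cone} keeps the hypotheses of \cite{Br}, which provide the family $M_t$.

\section{Ends and renormalized volume}

\subsection{The ends}
We use Epstein's description of the ends \cite{Ep}; see also \cite{KS} and \cite[\S2.2]{GMR}. A neighborhood of $X$ in $M$ is a product $X\times[r_0,\infty)$ with metric
\begin{equation}\label{end}
dr^2+\tfrac14\langle A_r\,\cdot\,,A_r\,\cdot\,\rangle_\sigma,\qquad A_r=e^rI+e^{-r}B,
\end{equation}
where $B$ is a symmetric endomorphism of $TX$ with trace $2$. At a point $x$ of the end, $e^{r}$ is the maximum of the ratio of the visual metric of $x$ to $\sigma$. Extend a projective chart $w$ to upper half space coordinates $(w,h)$. The visual metric is $2h|dz|/(h^2+|z-w|^2)$. Substituting $z=w+h^2y$ and maximizing in $y$ shows that $r+\log h$ is smooth up to $h=0$ and that
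\begin{equation}\label{height}
r(w,h)=\log\frac{2}{h\,\sigma(w)}+\frac{h^2}{4}|\nabla\log\sigma(w)|^2+O(h^4).
\end{equation}

\begin{lemma}\label{primitive}
Let $\theta$ be a smooth function on $M$ that equals $1$ outside a compact set. Then $\theta\,d\!\vol=d\beta$ for a bounded 2-form $\beta$ such that $|\beta-\frac12*dr|\to0$ as $r\to\infty$.
\end{lemma}

\pf Integrate the volume form along the normal geodesics, starting from $r_0$ in the ends and from infinity in the cusps. This gives bounded primitives with the stated behavior. Extend them over $M$. The error is a compactly supported 3-form. It is the differential of a form that vanishes far out in the cusps and is a constant multiple of the area form of $\sigma$ far out in each end. Such a form has norm $O(e^{-2r})$. \qed

Taking $\theta=1$, we see that integrable functions of bounded variation on $M$ satisfy
\begin{equation}\label{cheeger}
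\int_M|u|\le C_M\int_M|\nabla u|.
\end{equation}

\subsection{The difference of the volumes}
Let $M(T)$ be the complement of $\{r>T\}$. The {\em renormalized volume} $\Vren(M)$ is the constant term in the expansion of $\vol M(T)$ as $T\to\infty$. The level sets of $r$ have area element $\frac14(e^{2r}+2+e^{-2r}\det B)\,dA_\sigma$, so the divergent terms depend only on $X$.

Fix a smooth decreasing function $\kappa$ with $\kappa=1$ on $(-\infty,0]$ and $\kappa=0$ on $[1,\infty)$. On any of our manifolds let $\chi_T=\kappa(r-T)$, extended by $1$ off the ends. Then
\begin{equation}\label{Vdef}
V:=\Vren(\hat M)-\Vren(M)=\lim_{T\to\infty}\left(\int_{\hat M}\chi_T-\int_M\chi_T\right).
\end{equation}

Let $\Phi=\hat\Sigma-\Sigma$. We may assume $\Phi\neq0$. Let $\mu$ be the Beltrami differential $\overline\Phi/|\Phi|$, set equal to zero where $\Phi$ vanishes. For $|\lambda|<1$ let $M_\lambda$ and $\hat M_\lambda$ be the quasiconformal deformations of $M$ and $\hat M$ defined by $\lambda\mu$. They have the same conformal boundary $X_\lambda$. Let $V(\lambda)$ be the difference of their renormalized volumes.

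\begin{prop}\label{harnack}
If $V(\lambda)\ge V(0)-A$ for all $|\lambda|<k$, then $\|\Phi\|_1\le 2A/k$.
\end{prop}

\pf The derivative of $\Vren$ in the direction of a Beltrami differential $\nu$ is $\Re\int_X(\Sigma-\Sigma_F)\nu$, where $\Sigma_F$ is the Fuchsian structure. See \cite{KS}, see \cite{GM,GMR} for manifolds with cusps, and see \cite{BBB} for this normalization. The Fuchsian term cancels in the difference. If $f_\lambda:X\to X_\lambda$ is the quasiconformal map and $\Phi_\lambda$ is the difference of the projective boundaries, we get
$$dV=\Re\big(I(\lambda)\,d\lambda\big),\qquad I(\lambda)=\int_X\Phi_\lambda(f_\lambda)\,(\partial f_\lambda)^2\,\mu.$$
Solutions of the Beltrami equation depend holomorphically on $\lambda$. Hence so do both projective boundaries (compare \cite{Mc3}), and $I$ is holomorphic. Therefore $V(\lambda)$ is harmonic, and $|\nabla V(0)|=|I(0)|=\|\Phi\|_1$. Apply Harnack's inequality to the non-negative function $V(\lambda)-V(0)+A$. \qed

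\section{Smearing ideal tetrahedra}

Let $\cT$ be the space of regular ideal tetrahedra in $\hthree$. Each has volume $v_3=1.0149\ldots$, and no ideal tetrahedron has larger volume. Let $\cF$ be the space of oriented ideal triangles. Each $F\in\cF$ is a face, with the boundary orientation, of exactly one $\tau\in\cT$. We denote the center of this tetrahedron by $x_\tau$ or $x_F$. If $\bar F$ is $F$ with the opposite orientation, then $x_F$ and $x_{\bar F}$ are mirror images in the plane of $F$ and are at distance $\log 2$.

Let $m$ be the invariant measure on $\cT$ that pushes forward to volume under $\tau\mapsto x_\tau$. The tetrahedra containing a given point have measure $v_3$. We lift $m$ to $\cF$ by the four-to-one map $\cF\to\cT$. The lift is invariant under $F\mapsto\bar F$.

Write $\cT(M)$ and $\cF(M)$ for the quotients by $\Gamma$. A function $b$ on $\cF(M)$ is {\em odd} if $b(\bar F)=-b(F)$. Let $\delta b(\tau)$ be the sum of $b$ over the faces of $\tau$. On any quotient of $\hthree$, if $b$ is odd and $u(x_F)b(F)$ is integrable, then
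\begin{equation}\label{parts}
\int_{\cT(M)}u(x_\tau)\,\delta b(\tau)\,dm=\frac12\int_{\cF(M)}\big(u(x_F)-u(x_{\bar F})\big)\,b(F)\,dm.
\end{equation}

\subsection{The boundary term at infinity}
Fix $\eta>0$, small in terms of the manifolds being compared. A triangle is {\em small} if its vertices lie in $\Omega$ and have $\sigma$-diameter less than $\eta$. The small triangles in $\cF(M)$ correspond to cyclically ordered triples of diameter less than $\eta$ in $X$. So two manifolds with the same conformal boundary have the same small triangles.

\begin{lemma}\label{infinity}
Let $M_1$ and $M_2$ have the same conformal boundary $X$. Let $\theta$ and $\beta$ be as in Lemma \ref{primitive} on $M_2$, and put $b_2(F)=\int_F\beta$. Let $b_1$ be an odd function on $\cF(M_1)$ that is the sum of a bounded function and an integrable function and that agrees with $b_2$ on small triangles. Then, as $T\to\infty$,
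$$\frac1{v_3}\int_{\cT(M_1)}\chi_T(x_\tau)\,\delta b_1(\tau)\,dm=\int_{M_2}\chi_T\,\theta+o(1).$$
\end{lemma}

\pf By Stokes' theorem $\delta b_2(\tau)=v_3+\int_\tau(\theta-1)$. So the formula holds with $M_2$ and $b_2$ on the left, by Fubini's theorem and dominated convergence. Let $\Delta_i(F)=\chi_T(x_F)-\chi_T(x_{\bar F})$, computed in $M_i$. By \eqref{parts} it remains to show that
\begin{equation}\label{goal}
\int_{\cF(M_1)}\Delta_1b_1\,dm-\int_{\cF(M_2)}\Delta_2b_2\,dm\longrightarrow0.
\end{equation}
Put $\epsilon=e^{-T}$. The function $\Delta_i$ vanishes unless $x_F$ lies in the shell $|r-T|\le2$, which has volume $O(\epsilon^{-2})$.

{\em Triangles that are not small.} Suppose $x_F$ lies in the shell, at $(0,h)$ in a chart, so that $h\asymp\epsilon$. If $F$ is not small, one of its vertices has $|w|$ bounded below. For a given center such triangles have measure $O(\epsilon^2)$, so their total measure is bounded. After rescaling by $1/\epsilon$ one vertex tends to infinity, so the plane of $F$ becomes vertical. By \eqref{height}, $r(x_F)-r(x_{\bar F})\to0$. Thus $\Delta_i\to0$ uniformly on these triangles, and they contribute $o(1)$ to both integrals in \eqref{goal}.

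{\em Small triangles.} Label the vertices $z_1,z_2,z_3$ so that $z_1z_2$ is the shortest side for $\sigma$. Since $\Delta_ib_i$ does not depend on the orientation, we may integrate over labelled triples, up to a constant factor. Choose a projective chart $w$ for $M_2$ with $w(z_1)=0$ and $\sigma(0)=1$. Choose one for $M_1$ of the form
$$f(w)=w+aw^3+O(w^4).$$
These charts can be taken from compact families, so the estimates below are uniform in $z_1$. The vertices have coordinates $w_1=0,w_2,w_3$. Put $s=|w_2|$, $l=|w_3|$ and $\xi=w_2/w_3$. Our labelling confines $\xi$ to a compact subset of $\cx\setminus\{1\}$.

In a projective chart, $m$ is a constant multiple of $\prod d^2w_j\big/\prod_{j<k}|w_j-w_k|^2$. Since
$$\frac{f'(x)f'(y)(x-y)^2}{(f(x)-f(y))^2}=1+a(x-y)^2+O(|x|^3+|y|^3),$$
the measures $m_1$ and $m_2$ of the two manifolds satisfy
\begin{equation}\label{ratio}
\frac{dm_1}{dm_2}=1+\Re\Big(a\sum_{j<k}(w_j-w_k)^2\Big)+O(l^3).
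\end{equation}

Let $\rho_i^+$ and $\rho_i^-$ be the values of $r$ at $x_F$ and $x_{\bar F}$ in $M_i$. In $M_2$ these two points are the images, under the similarity $z\mapsto w_2z$, of the two centers for the triangle $(0,1,1/\xi)$. The latter depend smoothly on $\xi$ and have equal heights when $\xi=0$. So \eqref{height} gives
\begin{equation}\label{rho2}
\rho_2^\pm=-\log s+O(1),\qquad \rho_2^+-\rho_2^-=O(s/l).
\end{equation}
To pass to $M_1$ we make three changes. We replace $w_2$ by $w_2(1+aw_2^2+O(s^3))$. We replace $\xi$ by $\xi+a\xi(w_2^2-w_3^2)+O(sl^2)$. Finally, by \eqref{height} and the transformation rule for $\sigma$, we add $3\Re(aw^2)+O(|w|^3+h^3)$ to the function $r(w,h)$. Therefore
\begin{equation}\label{rho1}
\rho_1^\pm-\rho_2^\pm=\Re\big(aQ_\pm(w_2,w_3)\big)+O(sl^2),
\end{equation}
where $Q_\pm=O(sl)$ and $Q_\pm(\zeta w_2,\zeta w_3)=\zeta^2Q_\pm(w_2,w_3)$ for $\zeta\in\cx^*$.

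The small triangles contribute $\int D\,b_2\,dm_2$ to \eqref{goal}, where $D=\Delta_1\,dm_1/dm_2-\Delta_2$. By \eqref{ratio}--\eqref{rho1}, we have $D=O(sl)$, and $D=0$ unless $s\asymp\epsilon$. Substitute $w_j=\epsilon y_j$. Up to a constant,
$$dm_2=\epsilon^{-2}\,dA_\sigma(z_1)\,d\nu(y),\qquad d\nu=\frac{d^2y_2\,d^2y_3}{|y_2|^2|y_3|^2|y_2-y_3|^2}.$$
On the support of $D$ we have $|y_2|\asymp1$, while $|y_3|\asymp|y_3-y_2|$ is bounded below. There $\epsilon^{-2}D=O(|y_3|)$, which is $\nu$-integrable. As $b_2$ is bounded, we may pass to the limit under the integral sign.

By \eqref{ratio} and \eqref{rho1}, $\epsilon^{-2}D\to\Re(aQ(y))$, where $Q(e^{i\vartheta}y)=e^{2i\vartheta}Q(y)$. By Lemma \ref{primitive}, $b_2$ converges to the integral of $-\frac12*d\log h$ over the triangle $(0,y_2,y_3)$. This limit is invariant under rotation of $y$. So are $\nu$ and the limiting domain $\{|y_2|\le|y_3|,\ |y_2|\le|y_2-y_3|\}$. Hence the limiting integral is zero. \qed

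\subsection{The volume deficit}
Write $\hat M=\hthree/\hat\Gamma$. The inclusion of $\hat M$ in $M$ induces a surjection $\hat\Gamma\to\Gamma$, whose kernel we call $G$. It also induces an equivariant holomorphic covering $q:\hat\Omega\to\Omega$ that descends to the identity of $X$. Limit sets of geometrically finite groups with $\Omega\neq\emptyset$ have measure zero, so $q$ is defined almost everywhere.

Let $\Vol(q\tau)$ be the signed volume of the ideal tetrahedron spanned by the images of the vertices of $\tau$. Let $J(x)$ be the average of $\Vol(q\tau)/v_3$ over the regular tetrahedra centered at $x$. Then $J$ is a function on $\hat M$, and $|J|\le1$.

\begin{prop}\label{deficit}
$V=\int_{\hat M}(1-J)$. In particular $V\ge0$.
\end{prop}

\pf Apply Lemma \ref{infinity} with $M_1=\hat M$, $M_2=M$, $\theta=1$ and $b_1(F)=b_2(qF)$. Here $\delta b_1(\tau)=\Vol(q\tau)$, so $\int_{\hat M}\chi_TJ=\int_M\chi_T+o(1)$. Now use \eqref{Vdef} and monotone convergence. \qed

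The next lemma is a form of the fact that a bounded cohomology class pulled back from $\Gamma$ vanishes on $G$.

\begin{lemma}\label{iso}
If $u$ is an integrable function of bounded variation on $\hthree/G$, then
$$\left|\int uJ\right|\le\log2\int|\nabla u|.$$
\end{lemma}

\pf Let $b(F)$ be the signed volume of the cone from $\infty$ over $qF$. Since $q$ is $G$-invariant, $b$ is an odd function on $\cF(\hthree/G)$. We have $|b|\le v_3$ and $\delta b(\tau)=\Vol(q\tau)$. By \eqref{parts},
$$\left|\int uJ\right|\le\frac12\int|u(x_F)-u(x_{\bar F})|\,dm.$$
The segments from $x_F$ to $x_{\bar F}$ have length $\log 2$ and are invariantly distributed, four per unit volume. The mean of $|\cos|$ over the sphere is $1/2$. So the last integral is at most $2\log2\int|\nabla u|$. \qed

Both results use only the map $q$. They therefore apply to each pair $(\hat M_\lambda,M_\lambda)$, with $q$ conjugated by the quasiconformal maps. We write $J_\lambda$ for the resulting function on $\hat M_\lambda$.

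\section{Bounding the Schwarzian derivative}

We now smear in the other direction, from $M$ to $\hat M$. Let $\tilde\cC\subset\hthree$ be the preimage of $\cC$. Almost every $F\in\cF$ has its vertices in $\Omega$, has edges disjoint from $\tilde\cC$, and meets $\tilde\cC$ transversally in a finite number $n(F)$ of points. Let $n(\tau)$ be the sum of $n(F)$ over the faces of $\tau$. It is even. There are four triangles of area $\pi$ per unit volume, so Crofton's formula gives
\begin{equation}\label{crofton}
\int_{\cT(M)}n\,dm=\int_{\cF(M)}n\,dm=4\pi\cdot\tfrac12L_\cC=2\pi L_\cC.
\end{equation}

\begin{lemma}\label{cells}
To almost every $F\in\cF$ one can assign a sum $\hat F$ of $1+2n(F)$ oriented ideal triangles in $\hthree/G$, and to almost every $\tau\in\cT$ a finite sum $\hat\tau$ of oriented ideal tetrahedra in $\hthree/G$, all possibly degenerate, so that:
\begin{enumerate}
\item $F\mapsto\hat F$ is measurable, odd and $\Gamma$-equivariant;
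\item $\partial\hat\tau$ is the sum of $\hat F$ over the faces of $\tau$;
\item if $n(\tau)=0$, then $\hat\tau$ is a single tetrahedron;
\item if $F$ is small, then $\hat F$ projects to the corresponding small triangle of $\hat M$.
\end{enumerate}
\end{lemma}

\pf The identification of $\hat M$ with $M\setminus\cC$ lifts to a regular covering
$$\hthree\cup\hat\Omega\longrightarrow(\hthree\setminus\tilde\cC)\cup\Omega$$
with deck group $G$. Each component of the preimage of a deleted tubular neighborhood of $\tilde\cC$ determines a parabolic fixed point of $\hat\Gamma$. We work in the Klein model and include the ideal vertices in $F$ and $\tau$.

Triangulate $F$ by straight triangles whose vertices are the three corners and the $n(F)$ points of $F\cap\tilde\cC$. There are $1+2n(F)$ triangles. Make the finite choice involved measurably, equivariantly and independently of the orientation. Each triangle, with its vertices on $\tilde\cC$ removed, is simply connected and so lifts. In a lift, each vertex determines either a point of $\hat\Omega$ or a parabolic fixed point. These three points span an ideal triangle, which is well defined modulo $G$. Let $\hat F$ be the sum of these triangles. Then (1) holds. So does (4), because a small triangle lies in a half space that misses $\tilde\cC$.

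If $n(\tau)=0$, the sphere $\partial\tau$ lifts, and we let $\hat\tau$ be spanned by the four lifted vertices. Otherwise $\tau\cap\tilde\cC$ is a tame compact 1-manifold. Extend the triangulation of $\partial\tau$ to a topological triangulation of $\tau$ in which this 1-manifold is a subcomplex. Removing a union of proper faces from a simplex leaves a convex set, so each 3-simplex lifts once $\tilde\cC$ is removed. Its vertices on $\tilde\cC$ or in $\Omega$ determine ideal points as before. To the lifts of the other vertices assign ideal points in any $G$-equivariant way. Each 3-simplex now determines an ideal tetrahedron modulo $G$. In their sum $\hat\tau$ the interior faces cancel, which gives (2). \qed

Let $u_\tau$ be the multiplicity function of $\hat\tau$, that is, the signed sum of the indicator functions of its tetrahedra pushed forward to $\hthree/G$. Let $\bar u_\tau$ be its further pushforward to $\hat M$. By (2) and Lemma \ref{primitive}, the integral of $\bar u_\tau$ against a test function is determined by the chains $\hat F$. So $\bar u_\tau$ depends only on the class of $\tau$ in $\cT(M)$, and does so measurably.

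Let $\cT_1=\{\tau\in\cT(M):n(\tau)>0\}$. On $\cT_1$ we have $n(\tau)\ge2$, so $\partial\hat\tau$ has area at most $\pi(4+2n(\tau))\le4\pi n(\tau)$. By \eqref{crofton},
\begin{equation}\label{perimeter}
\int_{\cT_1}\left(\int_{\hthree/G}|\nabla u_\tau|\right)dm\le8\pi^2L_\cC.
\end{equation}
By \eqref{cheeger} and \eqref{perimeter}, the integral
$$u=\frac1{v_3}\int_{\cT_1}\bar u_\tau\,dm$$
converges absolutely in $L^1(\hat M)$. The function $u$ plays the role of the indicator function of a neighborhood of the link, but it need not take values in $[0,1]$. The next lemma accounts for this.

\begin{lemma}\label{upper}
$\displaystyle V\le\int_{\hat M}\big(u-2(u-1)^+\big)$, where $a^+=\max\{a,0\}$.
\end{lemma}

\pf Let $\psi:\hat M\to[0,1]$ be smooth with compact support. Apply Lemma \ref{infinity} with $M_1=M$, $M_2=\hat M$, $\theta=1-2\psi$ and $b_1(F)=\int_{\hat F}\beta$. The hypotheses hold by Lemma \ref{cells} and \eqref{crofton}. By Stokes' theorem $\delta b_1(\tau)=\int\theta\,\bar u_\tau$. If $\tau\notin\cT_1$ this is at most $v_3$, since $|\theta|\le1$ and $\hat\tau$ is one tetrahedron. Using dominated convergence on $\cT_1$ we get
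$$\int_{\hat M}\chi_T-2\int_{\hat M}\psi\ \le\ \int_M\chi_T+\int_{\hat M}(1-2\psi)u+o(1).$$
By \eqref{Vdef}, $V\le\int u-2\int\psi(u-1)$. Now let $\psi$ approximate the indicator function of $\{u>1\}$. \qed

We can now prove the main result.

\medskip\noindent
{\bf Theorem \ref{main}} {\em If $\cC$ is any drillable link in $M$, then $\|\hat\Sigma-\Sigma\|_1\le920L_\cC$.}

\medskip
\pf By a theorem of Reimann \cite{Re}, a $K$-quasiconformal conjugacy of Kleinian groups extends to an equivariant, volume preserving, $K^{3/2}$-bi-Lipschitz diffeomorphism of $\hthree$. See \cite[Appendix B]{Mc2} and \cite[\S3]{Fa}. For $|\lambda|<1/3$ we have $K<2$. Let $H:\hat M\to\hat M_\lambda$ be the resulting map. A volume preserving linear map multiplies areas by at most the norm of its inverse. So $H$ and its lifts multiply areas, and hence total variations, by at most $2^{3/2}$.

Put $u_\lambda=u\circ H^{-1}$. Apply Lemma \ref{iso} for $\hat M_\lambda$ to each $u_\tau\circ H^{-1}$ and integrate over $\cT_1$. By \eqref{perimeter},
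$$\int_{\hat M_\lambda}u_\lambda J_\lambda\le\frac{2^{3/2}\cdot\log2\cdot8\pi^2}{v_3}\,L_\cC\le153L_\cC.$$
If $0\le e\le2$ and $a$ is real, then $e\ge ae-2(a-1)^+$. Take $e=1-J_\lambda$ and $a=u_\lambda$. By Proposition \ref{deficit}, the fact that $H$ preserves volume, and Lemma \ref{upper},
$$V(\lambda)\ \ge\ \int_{\hat M}\big(u-2(u-1)^+\big)-\int_{\hat M_\lambda}u_\lambda J_\lambda\ \ge\ V(0)-153L_\cC.$$
Proposition \ref{harnack} with $k=1/3$ gives $\|\Phi\|_1\le918L_\cC$. \qed

\section{Tubes and the constant $\pi$}

For a geodesic link we can bound $V$ itself. Replacing a tube by a cusp and applying Perelman's work is the method of Agol, Storm and Thurston \cite{AST}. Viaggi \cite{Vi} saw that using the $L^{3/2}$-norm of the scalar curvature makes the resulting bound additive. We follow him, but choose the cusp so as to get the sharp constant. To deal with infinite volume we transplant into a closed manifold, as McCormick \cite{MC} does, following Reiris, for a spherical end.

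For a metric $g$ and a region $Z$ let $E(g,Z)=\int_Z|\scal_g/6|^{3/2}\,d\!\vol_g$.

\begin{lemma}\label{perelman}
Let $g$ be a metric on $\hat M$ that equals the hyperbolic metric $\hat g$ outside a compact subset of $\hat M(T)$. Then $E(g,\hat M(T))\ge\vol_{\hat g}\hat M(T)$.
\end{lemma}

\pf Every metric $g'$ on a closed hyperbolic 3-manifold $P$ satisfies $E(g',P)\ge\vol(P)$. This follows from Perelman's computation of the Yamabe invariant and H\"older's inequality; see \cite[\S93]{KL} and \cite[\S2]{Vi}.

By Brooks' theorem \cite{Bk}, $\hat M$ is a smooth geometric limit of finite volume hyperbolic manifolds; see \cite{FPS}. After Dehn filling we may take these to be closed manifolds $(P_n,g_n)$. Use the approximating embeddings to transfer the compactly supported tensor $g-\hat g$ to $P_n$, and add it to $g_n$. For large $n$ this gives a metric $g_n'$, and
$$0\le E(g'_n,P_n)-\vol(P_n)\longrightarrow E(g,\hat M(T))-\vol_{\hat g}\hat M(T).$$
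\qed

\begin{prop}\label{tube}
If $\cC$ is a geodesic link with disjoint embedded tubes of radii $R_c$, then
$$V\le\frac\pi2\sum_cL_c\left(1+e^{-2R_c}\coth2R_c\right).$$
\end{prop}

\pf We modify the metric of $M$ in three places to obtain a metric to which Lemma \ref{perelman} applies.

{\em The tubes.} Fix $c$ and a radius $R<R_c$. The metric
$$d\rho^2+e^{2a(\rho)}\big(e^{2b(\rho)}d\vartheta^2+e^{-2b(\rho)}dz^2\big)$$
has scalar curvature $-4a''-6(a')^2-2(b')^2$. On the hyperbolic tube $e^{2a}=\sinh\rho\cosh\rho$, so $a'=\coth2\rho$. On $-\infty<\rho\le R$ replace $a$ by its tangent line at $R$, and replace $b$ by the constant $b(R)$. The corner can be smoothed with $a'$, $a''$ and $b'$ bounded, so smoothing changes $E$ by as little as we like.

The new piece is a cusp with scalar curvature $-6\coth^22R$. Its boundary has area $\pi L_c\sinh2R$, so its volume is $\pi L_c\sinh2R/(2\coth2R)$. The tube it replaces has volume $\frac\pi2L_c(\cosh2R-1)$. So $E$ increases by
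$$\frac\pi2L_c\big(\cosh2R\coth2R-\cosh2R+1\big)=\frac\pi2L_c\big(1+e^{-2R}\coth2R\big).$$

{\em The cusps.} Cut each cusp of the new metric, and the corresponding cusp of $\hat M$, along tori of area $\epsilon$. Join the main part of the first manifold to the deep part of the cusp of $\hat M$ by a collar with metric $d\rho^2+\epsilon g_\rho$. Here $g_\rho$ is a fixed path of flat metrics that matches the two sides smoothly, with the tori identified by the affine map in the given isotopy class. The scalar curvature of the collar does not depend on $\epsilon$. So $E$ changes by $O(\epsilon)$.

{\em The ends.} Let $B$ and $\hat B$ be the endomorphisms in \eqref{end} for $M$ and $\hat M$. On $r\ge T$ use \eqref{end} with $\chi_TB+(1-\chi_T)\hat B$ in place of $B$. This endomorphism still has trace $2$. For a metric $dr^2+g_r$ whose level sets have second fundamental form ${\rm II}$ with trace $\mathcal H$,
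$$\scal=\scal(g_r)-2\,\partial_r\mathcal H-\mathcal H^2-|{\rm II}|^2.$$
We have $\det A_r=e^{2r}+2+O(e^{-2r})$, with the same bound on derivatives of the error. The trace-free part of ${\rm II}$ is $O(e^{-2r})$. Hence each term differs by $O(e^{-4r})$ from its value in a Fuchsian end, and $\scal=-6+O(e^{-4r})$. The volume element also agrees with that of $M$ up to a relative error $O(e^{-4r})$. So the shell $T\le r\le T+1$ changes $E$ by $O(e^{-2T})$.

Lemma \ref{perelman} now bounds $\vol\hat M(T+2)-\vol M(T+2)$ by the sum of the tube terms and these errors. Let $\epsilon\to0$, $T\to\infty$ and $R\to R_c$. \qed

\noindent
{\bf Proof of Theorem \ref{sharp}.} By Proposition \ref{deficit}, $V(\lambda)\ge0$ on the unit disk. Proposition \ref{harnack} with $A=V(0)$ and $k=1$ gives $\|\Phi\|_1\le2V$. The second inequality follows from Proposition \ref{tube}. The last assertion is proved in Proposition \ref{example}. \qed

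\section{Cone-manifolds}

We cannot vary the conformal boundary of a cone-manifold freely. Instead we bound the derivative $\Phi_t$ of the path $\Sigma_t$.

We recall the setting of \cite[\S2]{Br}. The derivative of $M_t$ is represented by a closed 1-form $\omega$ with values in the flat bundle of germs of Killing fields. A Killing field $P$ has norm $(|P(x)|^2+|(iP)(x)|^2)^{1/2}$ at $x$. We say that $\omega$ {\em extends continuously} to $\Phi$ if the following holds near each point of $X$: we can write $\omega=ds$ so that the vector fields $x\mapsto s(x)(x)$ and $x\mapsto(is(x))(x)$ extend continuously to $v$ and $iv$, where $v$ is a holomorphic vector field with $v'''dw^2=\Phi$ in projective charts.

Let $U$ be a closed tubular neighborhood of the singular locus, and let $N=M_t\setminus U$. Let $A\subset N$ be the set of points at distance less than $2$ from $U$. Below, $C$ denotes universal constants.

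\begin{prop}\label{linear}
If a closed form $\omega$ on $N$ extends continuously to $\Phi$, then
$$\|\Phi\|_1\le C\left(\vol(A)\int_N\|\omega\|^2\right)^{1/2}.$$
\end{prop}

\pf We may assume that $\omega$ is square integrable. Fix $\zeta\in X$ and a projective chart $w$ with $w(\zeta)=\infty$. Choose $\varrho$ so large that the half space $H=\{|w|^2+h^2\ge\varrho^2\}$ embeds in $N\setminus A$ and lies in the neighborhood where $s$ and $v$ are defined. The top of each vertical line is a geodesic ray in $N$. Continue it downward for as long as it stays in $N$. This gives a contractible open set $D\supset H$ and a local isometry $e:D\to N$. We pull $\omega$ back to $D$ and extend $s$ so that $\omega=ds$ there.

{\em A residue formula.} Let $f(w,h)$ be the value at the ideal point $w$ of the projective vector field $s(w,h)$. The Killing field with boundary values $P(z)\,\partial/\partial z$ has horizontal part $P(w)-\frac12h^2\overline{P''}$ at $(w,h)$. Comparing $P$ with $iP$, we see that $|P(w)|\le h\|P\|$, and that $f(w,h)\to v(w)$ uniformly on $|w|=\varrho$ as $h\to0$. In $df\wedge dw$ the term that comes from moving the point of evaluation drops out. Therefore
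$$|df\wedge dw|\le Ch^2\|\omega\|.$$
Write $\Phi=\phi\,d(1/w)^2$. The coefficient of $1/w$ in the Laurent series of $v$ is $-\phi(\zeta)/6$. So
$$|\phi(\zeta)|=\frac3\pi\left|\oint_{|w|=\varrho}v\,dw\right|.$$

{\em A cutoff.} For $x\in D$ let $\gamma_x:[0,\infty)\to N$ be the image of the upward ray from $x$. Define
$$k(x)=\min\Big\{1,\ \min_{y\ge0}d(\gamma_x(y),U)\Big\},$$
and put $k=0$ off $D$. Upward rays converge, so $k$ is 1-Lipschitz on $\hthree$. It equals $1$ on $H$. Suppose that $0<k(x)<1$ and that the minimum is attained at time $y$. Horizontal displacements are contracted by the factor $e^{-y}$ at that time. If $y>0$, small vertical displacements do not increase $k$. So $|\nabla k|\le e^{-y}$ at $x$ if $k$ is differentiable there. Since $\gamma_x$ lies in $A$ during $[y,y+1]$, we have almost everywhere
$$|\nabla k(x)|\le g(x):=2\int_0^\infty e^{-y}\,1_A(\gamma_x(y))\,dy.$$

Apply Stokes' theorem to $k\,df\wedge dw$ on the cylinder $\{|w|\le\varrho,\ \epsilon\le h\le\varrho\}$. Its top and side lie in $H$, where the form is $d(f\,dw)$. This gives
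\begin{equation}\label{stokes}
\left|\oint_{|w|=\varrho}f(w,\epsilon)\,dw\right|\le C\int_Dg\,\|\omega\|\,h^2\,d\!\vol+C\int_{D\cap\{|w|\le\varrho,\ h=\epsilon\}}\|\omega\|\,d^2w.
\end{equation}

{\em Integration over $\zeta$.} The map $(\zeta,x)\mapsto\gamma_x'(0)$ is a bijection onto the set $S$ of unit vectors whose forward rays stay in $N$ and converge to a point of $X$. In the coordinate $1/w$, the visual area density of $(w,h)$ at $\zeta$ is $4h^2$. So $h^2\,d\!\vol\,d^2\zeta$ is a constant multiple of Liouville measure on $S$.

It follows that $\int_D\|\omega\|^2\,d^2w\,dh/h$ is finite for almost every $\zeta$. For such $\zeta$ the last term of \eqref{stokes} tends to zero along a sequence $\epsilon\to0$. Integrating over $\zeta$ we obtain
$$\|\Phi\|_1\le C\int_Sg\,\|\omega\|\le C\,\|g\|_{L^2(S)}\left(\int_N\|\omega\|^2\right)^{1/2}.$$
The forward geodesic flow maps $S$ injectively into itself and preserves Liouville measure. By Minkowski's inequality, $\|g\|_{L^2(S)}\le C\vol(A)^{1/2}$. \qed

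\noindent
{\bf Proof of Theorem \ref{cone}.} Let $0<t\le\alpha$ and $R=\sinh^{-1}\sqrt2$. By \cite[Theorem 3.5 and Proposition 4.1]{Br}, $L_\cC(t)\le L_\cC(\alpha)$ and the tubes $U$ of radius $R$ are embedded. By \cite[Theorem 2.3]{Br}, the Hodge representative $\omega$ of the derivative extends continuously to $\Phi_t$. The boundary estimate of Hodgson and Kerckhoff \cite[\S2]{HK}, in the form given in the proof of \cite[Proposition 4.2]{Br}, is
$$\int_N\|\omega\|^2\le\frac{\cosh R\,\area(\partial U)}{t^2\sinh^3R\,(2\cosh^2R+1)}=\frac{3L_\cC(t)}{14\,t}.$$
Every point of $A$ is joined to the singular locus by a perpendicular of length less than $R+2$. So $\vol(A)\le\frac12tL_\cC(t)\sinh^2(R+2)$. Proposition \ref{linear} gives
$$\|\Phi_t\|_1\le CL_\cC(t)\le CL_\cC(\alpha).$$
Integrate in $t$. The case $t=0$ follows by continuity. \qed

\section{Pointwise bounds and an example}

\noindent
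{\bf Proof of Corollary \ref{norms}.} Let $\Phi$ be a holomorphic quadratic differential on $X$. Let $D$ be a disk about a lift of $z$ in the universal cover, with radius a quarter of the Margulis constant of $\mathbb{H}^2$. The mean value inequality gives $\|\Phi(z)\|\le C\int_D|\Phi|$. The deck transformations that move $D$ to meet itself lie in a cyclic group. If its generator moves the center a distance $d_1$ and its $j$th power moves it a distance $d_j$, then $\sinh(d_j/2)\ge|j|\sinh(d_1/2)\ge|j|\inj(z)$. So $D\to X$ has multiplicity at most $C/\min\{1,\inj(z)\}$, and
$$\|\Phi(z)\|\le\frac{C\,\|\Phi\|_1}{\min\{1,\inj(z)\}}.$$
The first two inequalities now follow from Theorems \ref{main} and \ref{cone}.

If $X$ is incompressible in $M$, it is incompressible in $\hat M$. By Nehari's theorem, $\Sigma$ and $\hat\Sigma$ are both within $3/2$ of the Fuchsian structure in the $L^\infty$-norm. So $\Phi=\hat\Sigma-\Sigma$ satisfies $\|\Phi\|_p^p\le3^{p-1}\|\Phi\|_1$. \qed

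One family shows that the constant $\pi$, the factor $1/\inj(z)$ and the exponent $1/p$ are all optimal.

\begin{prop}\label{example}
Let $M$ be Fuchsian and let $\cC$ be a simple closed geodesic of length $\ell$ on its totally geodesic surface. As $\ell\to0$,
$$\|\Phi\|_1/\ell\to\pi\qquad\text{and}\qquad\liminf\|\Phi\|_p^p/\ell>0.$$
Moreover $\|\Phi(z)\|\to1/2$ on the two copies of $\cC$ in $X$, where $\inj(z)=\ell/2$.
\end{prop}

\pf Identify the universal cover of a component of $X$ with the strip $0<\operatorname{Im}w<\pi$, so that the curve acts by $w\mapsto w+\ell$. The developing map of $\Sigma$ is $e^w$, whose Schwarzian derivative is $-\frac12dw^2$.

In $\hat M$ the curve is homotopic into the cusp, and $X$ is incompressible. So the developing map $f$ of $\hat\Sigma$ is univalent, and we can normalize it so that it omits $\infty$ and $f(w+\ell)=f(w)+1$. By Koebe's theorem the functions $f'/f'(i\pi/2)$ form a normal family. They have period $\ell$, so every limit as $\ell\to0$ is constant. Hence the Schwarzian derivative of $f$ tends to zero, and $\Phi\to\frac12dw^2$ locally uniformly. On the middle line of the strip $\sigma=|dw|$, which gives the pointwise statement.

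Fix $\eta>0$. By the collar lemma the rectangle $[0,\ell)\times(\eta,\pi-\eta)$ embeds in $X$ when $\ell$ is small. This gives the $L^p$ statement. Since $X$ has two components, it also gives $\liminf\|\Phi\|_1/\ell\ge\pi-2\eta$. The tube radius tends to infinity, so the inequality of Theorem \ref{sharp} gives $\limsup\|\Phi\|_1/\ell\le\pi$. \qed

\end{document}
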